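\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{a4wide}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{conjecture}[thm]{Conjecture}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\DeclareMathOperator{\Lk}{Lk}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\rel}{rel}

\begin{document}
\title{Torsion groups can act on finite-dimensional CAT(0)-complexes without a fixed point}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For every odd prime $p$ we construct an infinite $p$-group with two generators which acts properly discontinuously on a complete, locally finite, piecewise Euclidean CAT(0)-complex of dimension three. This disproves a conjecture of Norin, Osajda and Przytycki. The same group acts on a complete CAT(0)-space of dimension two without a fixed point in the space or at infinity. Both dimensions are the smallest possible. In particular, the Liouville hypothesis in the fixed point theorem of Izeki and Karlsson cannot be removed. We also show that it can be replaced by a law, or more generally by the existence of short relations. The construction uses orbifold cones, Delaunay triangulations and a telescope of Euclidean collars.
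\end{abstract}

\section{Introduction}

Finitely generated torsion groups fix a point whenever they act on a real tree \cite[Proposition II.2.15]{MS84} or on a finite-dimensional CAT(0) cube complex \cite{Sa95}. Their relation to nonpositive curvature in general has been discussed since Gromov's essay \cite[4.5.C]{Gr87}. One form of the problem is the following (compare \cite{Sw99,Be00,IK26}):

\emph{Can an infinite, finitely generated torsion group act properly discontinuously on a proper CAT(0)-space?}

Norin, Osajda and Przytycki proved that such groups have a fixed point on every two-dimensional CAT(0)-complex \cite[Theorem 1.1]{NOP22}. Their complexes are complete and may have infinitely many shapes of cells. They proposed:

\begin{conjecture}\label{conj}
(\cite[Conjecture 1.5]{NOP22}) If a finitely generated group acts on a finite-dimensional CAT(0)-complex with no global fixed point, then it has an element of infinite order.
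\end{conjecture}

Izeki and Karlsson \cite[Theorem 2]{IK26} proved that a finitely generated, weakly Liouville group whose real linear representations all have finite image fixes a point in every complete finite-dimensional CAT(0)-space on which it acts. Hou, Izeki, Ji, Karlsson and Wu \cite{HIJKW26} extended this to amenable groups and to groups of bounded exponent, and showed that torsion subgroups of CAT(0) groups are finite. Schillewaert \cite{Sc26} replaced the bound on the exponent by a uniform gap condition on the action. Each of these theorems makes an additional assumption on the group or on the action. We show that some such assumption is unavoidable. Our main result is:

\begin{thm}\label{thm:main}
For every odd prime $p$ there is an infinite $p$-group $\Gamma$ with two generators which acts properly discontinuously, by simplicial isometries, on a complete, locally finite, piecewise Euclidean CAT(0) simplicial complex of dimension $3$. In particular, Conjecture \ref{conj} is false.
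\end{thm}

This also answers the question above affirmatively. For general CAT(0)-spaces, with dimension understood in the sense of Kleiner \cite{Kl99} as in \cite{IK26}, one dimension less suffices:

\begin{thm}\label{thm:two}
The group $\Gamma$ of Theorem \ref{thm:main} acts by isometries on a complete CAT(0)-space $Z$ of dimension $2$ without a fixed point in $Z\cup\partial Z$.
\end{thm}

These statements are sharp in the following respects:
\begin{itemize}
\item There is no fixed point free action on a complex of dimension $2$ by \cite{NOP22}, nor on a space of dimension $1$ by \cite{MS84}.
\item The exponent of $\Gamma$ must be unbounded by \cite{HIJKW26}, and the complex must have infinitely many shapes of cells, see Remark \ref{rem:shapes}.
\end{itemize}

The orders of the elements of $\Gamma$ cannot even grow too slowly. For a group with a finite generating set, let $\rel(n)\in\mathbb N\cup\{\infty\}$ be the least number such that any two elements of word length at most $n$ satisfy a nontrivial relation of length at most $\rel(n)$.

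\begin{thm}\label{thm:law}
Let $G$ be a finitely generated group which has a fixed point whenever it acts by isometries on a finite-dimensional Euclidean space. If $\sum_k\rel(2^k)^{-2}=\infty$, then every isometric action of $G$ on a complete CAT(0)-space of finite dimension has a global fixed point.
\end{thm}

The series diverges for every group satisfying a law. By Schur's theorem, both hypotheses hold for torsion groups whose elements of length at most $n$ have order $O(\sqrt{\log n})$. This extends \cite[Theorem 1.2(2)]{HIJKW26}, and the proof is a quantitative form of the block-swap argument of that paper.

The group $\Gamma$ is obtained from a free group by killing large powers of its elements one at a time, each by an orbifold disc attached along a closed geodesic. This scheme goes back to Gromov \cite{Gr87,Gr01}. Mart\'{\i}nez-Pedroza and Wise \cite[Theorem 9.1]{MW13} attach such a disc to a negatively curved $2$-complex when the translates of the axis meet it in discrete sets. The use of thin triangles to separate overlapping geodesics, and of comparison triangles to gain angle, is found in work of Brown, see \cite[Lemma 2.31]{Br16}. Section \ref{sec:cone} is a version of these ideas.

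Before each step the $2$-complex has to be subdivided and its metric changed, so that the limit is only a space. To obtain a complex we realize each change by a three-dimensional Euclidean collar, with the old $2$-complex at the bottom and the new one at the top (Section \ref{sec:collar}). Finitely many collars bring any given axis into the $1$-skeleton (Section \ref{sec:axis}).

\section{Strict complexes and a gluing lemma}

Complexes are locally finite and glued from Euclidean polyhedra by isometries of faces. Groups act by cellular isometries. Until Section \ref{sec:proofs} all actions are proper and cocompact, and all choices are made equivariantly. Angles are measured in the length metric of the link, so they may exceed $\pi$. A closed geodesic means a closed local geodesic.

A complex of dimension at most $3$ is locally CAT(0) if and only if no link of an edge or of a vertex contains a closed geodesic shorter than $2\pi$. If it is also simply connected, then it is CAT(0). See \cite[II.4.1, II.5.2, II.5.4]{BH99}.

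Fix an odd prime $p$. A simply connected simplicial $2$-complex $X$ with an action of a group $\Gamma$ is called \emph{strict} if it is the union of its triangles and
\begin{itemize}
\item[(a)] vertex stabilizers are finite $p$-groups and edge stabilizers are trivial,
\item[(b)] adjacent vertices lie in different orbits,
\item[(c)] the link of every vertex has girth greater than $2\pi$.
\end{itemize}
We put $\chi(\Gamma,X)=\sum(-1)^{\dim\sigma}/|\Gamma_\sigma|$, where $\sigma$ runs over the orbits of simplices.

Suppose that $X$ is a subcomplex of $Y$. For a vertex or an edge $\sigma$ of $X$, write $L=\Lk(\sigma,X)$ and $\Lambda=\Lk(\sigma,Y)$. Let $d_L$ be the length metric of $L$, which is infinite between different components. An \emph{excursion} is a nonconstant local geodesic in $\Lambda$ which meets $L$ exactly in its endpoints $x,x'$. We say that $(Y,X)$ has \emph{margin} $\eta$ if, for all $\sigma$, the length $l$ of every excursion satisfies
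\begin{equation}\label{eq:margin}
l+\min\{\pi,d_L(x,x')\}\geq2\pi+\eta .
\end{equation}
A \emph{stage} is a triple $(\Gamma,Y,X)$ where $\Gamma$ acts on a CAT(0)-complex $Y$ of dimension at most $3$, the subcomplex $X$ is invariant and strict, and $(Y,X)$ has positive margin. The margin allows us to attach complexes in which $X$ is not quite convex.

\begin{lem}\label{lem:glue}
Let $Y$ and $Y'$ be locally CAT(0) complexes of dimension at most $3$ containing $X$, and let $(Y,X)$ have margin $\eta>0$. Suppose that for each vertex or edge $\sigma$ of $X$ the link $M=\Lk(\sigma,Y')$ satisfies
\begin{equation}\label{eq:almost}
d_M(x,x')\geq\min\{\pi,d_L(x,x')\}-\eta\qquad(x,x'\in L).
\end{equation}
Then $Y\cup_XY'$ is locally CAT(0).
\end{lem}

\begin{proof}
A closed geodesic in $\Lambda\cup_LM$ shorter than $2\pi$ lies neither in $\Lambda$ nor in $M$, so it contains an excursion. Excursions are longer than $\pi$, so it contains only one, and the rest is a path in $M$. By \eqref{eq:margin} and \eqref{eq:almost} the total length is at least $2\pi$, a contradiction.
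\end{proof}

\section{Coning off an axis}\label{sec:cone}

\begin{prop}\label{prop:cone}
Let $(\Gamma,Y,X)$ be a stage. Suppose that $w\in\Gamma$ translates a bi-infinite edge path $A\subset X$ whose angle at every vertex is greater than $\pi$. Then the stabilizer of $A$ is an infinite cyclic group $\langle u\rangle$. For every sufficiently large power $N$ of $p$ there is a stage $(\Gamma^+,Y^+,X^+)$ with
\[
\Gamma^+=\Gamma/\langle\!\langle u^N\rangle\!\rangle,\qquad\chi(\Gamma^+,X^+)=\chi(\Gamma,X)+1/N .
\]
The complex of groups $Y^+/\Gamma^+$ is the union of $Y/\Gamma$ and $X^+/\Gamma^+$ along $X/\Gamma$.
\end{prop}

\begin{proof}
Call the translates of $A$ \emph{lines}. They are geodesics. By (a), and since $p$ is odd, the stabilizer of $A$ acts faithfully and without reflections on $A$. It is therefore generated by an element $u$, which shifts $A$ by $n$ edges, say. Two distinct lines share at most $n$ edges. Indeed, if $A$ and $gA$ share $n+1$ consecutive edges, then for suitable signs $u^{\pm1}$ and $gu^{\pm1}g^{-1}$ both take the first of these edges to the last. They are then equal, and $A=gA$.

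\emph{Separating the lines.} Along each edge $e$ which lies in a line, attach an isosceles triangle with base $e$, base angles $\alpha$ and a new apex $m_e$. A \emph{turn} at a vertex $v$ is an unordered pair $\{e,f\}$ of edges at $v$ lying in a common line. For each turn, attach along $[m_e,v]\cup[v,m_f]$ a triangle with angle $\pi-\delta$ at $v$. We first choose $\delta$ small. Then we choose $\alpha$ smaller than the two other angles of all the latter triangles. This is possible since these angles have positive limits as $\alpha\to0$.

The old link $L$ of $v$ gains a pendant arc of length $\alpha$ at each edge $e$ in question, and a long arc of length $\pi-\delta$ between the tips of two pendant arcs for each turn. Consider an embedded cycle which is not contained in $L$.
\begin{itemize}
\item If it has one long arc, its length is at least $\pi-\delta+d_L(e,f)$, where $d_L(e,f)>\pi$.
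\item If it has two long arcs, they belong to different turns, so it also contains an edge of $L$.
\item Otherwise its length is at least $3(\pi-\delta)$.
\end{itemize}
For small $\delta$ the length exceeds $2\pi$ in all cases. The link of $m_e$ is a tree. Thus (c) still holds. So does (a), since a group of odd order cannot exchange the edges of a turn. The new complex collapses equivariantly onto the old one.

Replace each line, with edges $e_i$, by the path with vertices $m_{e_i}$. Its angle at $m_{e_i}$ is $\pi-2\alpha$ plus two angles greater than $\alpha$, and so it exceeds $\pi$. Two new lines share $k$ vertices exactly when the old ones share $k$ edges. Hence after $n+1$ such steps the lines are pairwise disjoint.

\emph{Attaching the cone.} The lines now project to an embedded circle in the quotient, which represents $u$ and has trivial local groups. Attach the cone over this circle, made of isosceles triangles with very long legs, and give its apex the local group $\mathbb Z/N$. The link of a vertex of a line gains one arc, of length close to $\pi$, between two points at distance greater than $\pi$. The link of the apex in the local development is a circle, which is longer than $2\pi$ when $N$ is large. So (c) holds. The fundamental group is now $\Gamma^+$, and $\chi$ has increased by $1/N$.

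To restore (b), replace each added triangle by the triangle of curvature $-\kappa$ with the same side lengths. Subdivide it by joining its centroid to its vertices and to the midpoints of those sides which are not in $X$. Then replace each small triangle by the Euclidean triangle with the same side lengths. This last operation strictly increases all angles, so (c) holds at the centroids and midpoints. At the other vertices it persists if $\kappa>0$ is small.

Let $\eta$ be the margin of $(Y,X)$, and take $\delta<\eta/2$ in the first separation step. Only that step changes the links at $X$. If $L^+$ is the final link of a vertex of $X$, then a reduced path in $L^+$ which leaves $L$ and returns has length at least $\pi-2\delta$. Hence
\[
d_{L^+}\geq\min\{\pi,d_L\}-2\delta\quad\text{on }L .
\]
The links of edges of $X$ only gain isolated points. By Lemma \ref{lem:glue}, applied in the local developments, attaching the new triangles to $Y/\Gamma$ gives a nonpositively curved complex of groups. Such a complex of groups is developable, with CAT(0) universal development \cite[III.$\mathcal C$.4.17]{BH99}. Call this development $Y^+$. The two-dimensional complex of groups constructed above has the same fundamental group, so its preimage $X^+\subset Y^+$ is simply connected, and hence strict. The excursions of $(Y^+,X^+)$ are those of $(Y,X)$, so the margin is at least $\eta-2\delta$.
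\end{proof}

\section{Existence of collars}\label{sec:collar}

Let $G$ be a finite metric graph with edges shorter than $\pi$. Let $h$ be a function on the Euclidean cone over $G$ which is linear on each sector. We also regard $h$ as a function on $G$, so that $h''+h=0$ along the edges. We call $h$ \emph{strictly convex} if
\begin{itemize}
\item[(C1)] the derivatives of $h$ along any two distinct edges issuing from a vertex of $G$ have positive sum,
\item[(C2)] $h(\xi)+h(\xi')>0$ whenever $d_G(\xi,\xi')\geq\pi$.
\end{itemize}
These conditions are open with respect to the edge lengths of $G$ and the values of $h$ at its vertices.

A \emph{weight} on a simplicial $2$-complex is an invariant real function $z$ on the vertices. It defines at each vertex $y$ a function $h_y$ on the cone over $\Lk(y)$, linear on each sector, by
\[
h_y(y'-y)=|y'-y|^2+z(y')-z(y)\qquad\text{for the edges }[y,y'].
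\]
Equivalently, let $\psi$ be the function which equals $z$ at the vertices and for which $\psi(x)+|x|^2$ is affine on each triangle. Then $h_y$ is the differential of $\psi$ at $y$. The weight is \emph{regular} if all $h_y$ are strictly convex.

Let $X$ be strict. For each edge $e$, let $S_e$ be either $e$ itself or a convex polygon which has $e$ as a side and has a unique vertex farthest from the line of $e$. Place the three polygons $S_e$ inside each triangle $\Delta$, and assume that they leave a positive angle at each corner. Removing them leaves a polygon $\Delta'$ bounded by three concave chains. Glue the polygons $\Delta'$ along these chains and triangulate them by diagonals. We call the resulting complex $X'$ a \emph{bending} of $X$. It is equivariantly homeomorphic to $X$. The vertices of each $\Delta'$ lie in distinct orbits, and $X'$ satisfies (a) and (b).

The bending is \emph{good} if $X'$ is strict and has a regular weight for which also
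\[
h_{y,s}=h_y+4\langle\,\cdot\,,y-s\rangle
\]
is strictly convex, for each new vertex $y$ of each $S_e$ and each point $s\in e$. The scalar product is taken in the planes of the triangles containing $e$. For an old vertex $y$ we put $h_{y,y}=h_y$.

\begin{prop}\label{prop:collar}
Let $(\Gamma,Y,X)$ be a stage and let $X'$ be a good bending of $X$. For all large $R$ there is a stage $(\Gamma,Y\cup_XC,X_R)$ with the following properties. The collar $C$ is homeomorphic to $X\times[0,1]$, and its bottom $X$ and top $X_R$ are at distance at least $1$. The complex $X_R$ is equivariantly isomorphic to $X'$, and its edge lengths tend to half those of $X'$ as $R\to\infty$.
\end{prop}

\begin{proof}
Limits and the symbol $o(1)$ refer to $R\to\infty$.

\emph{Step 1: the blocks.} Place a triangle $\Delta$ of $X$ horizontally in $\mathbb R^3$, with its circumcentre at the origin. Let $O$ be the point above it at distance $R$ from its vertices. Rotate each $S_e$ about $e$, by an angle tending to $0$, until it is perpendicular to the plane through $O$ and $e$. Let $\hat y$ be the resulting position of a vertex $y$ of $\Delta'$. Let $y^*$ be the point on the ray from $O$ through $\hat y$ with
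\[
|y^*-O|^2=(R^2-z(y))/4 .
\]
Since $|\hat y-O|^2-R^2$ is bounded, we have $2y^*-O\to y$.

Let $a=y_0,y_1,\dots,y_n=b$ be the vertices of $S_e$, where $e=[a,b]$, and let $y_j$ be the farthest one. The \emph{wall} over $e$ is the union of the triangles
\[
a\,y_i^*y_{i+1}^*\quad(i<j),\qquad a\,b\,y_j^*,\qquad b\,y_i^*y_{i+1}^*\quad(i\geq j).
\]
If $S_e=e$, the wall is the planar quadrilateral $abb^*a^*$. Up to congruence, the wall does not depend on the triangle $\Delta\supset e$. The \emph{block} over $\Delta$ is the polyhedron bounded by $\Delta$, the three walls, and the triangles $y^*y'^*y''^*$ corresponding to the triangles of $\Delta'$. This surface is embedded for large $R$. Indeed, after dividing heights by $R$, it converges to the boundary of a polyhedron whose section at height $t/2$, for $0\leq t\leq1$, is the triangle $(1-t/2)\Delta$ with the polygons $(1-t)e+(t/2)S_e$ removed.

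Gluing the blocks along the walls gives $C$ and its top $X_R$. They have the stated shape, and $X_R$ is strict for large $R$.

\emph{Step 2: the links of $C$.} Call an edge \emph{long} if it joins the bottom to the top. The directions of the long edges tend to the vertical. The link of $[a,a^*]$ tends to $\Lk(a,X')$. Every other long edge lies in a single wall, and every block containing it has dihedral angle greater than $\pi$ there, by the convexity of $S_e$ and the choice of $y_j$. So the links of long edges have girth greater than $2\pi$. The links of the top and bottom edges are trees. Hence the vertex links of $C$ are locally CAT(1).

Let $M$ be the link of a vertex of $C$, and let $L\subset M$ be its link in the bottom or the top. We claim that
\begin{equation}\label{eq:large}
\text{every closed geodesic in $M$ is longer than $2\pi$.}
\end{equation}
Let $P\in M$ be the direction of $[a,a^*]$ if the vertex is a bottom vertex $a$, and the direction of a long edge if it is a top vertex. Each block at the vertex contributes a spherical polygon to $M$, with $P$ on its boundary. This polygon is cut by diagonals into convex triangles, so it is CAT(1). Its points are within distance $\pi/2+o(1)$ of $P$. The polygons are glued along broken arcs issuing from $P$. These have reflex angles at their breaks, so they are geodesics of the polygons.

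The distance functions from $P$ in the polygons therefore fit together, and each point of $M$ is joined to $P$ by a geodesic which depends continuously on the point. By Alexandrov's patchwork \cite[II.4.9]{BH99}, CAT(1) comparison holds for triangles with vertex $P$ and a short opposite side. Thus $f=\cos d(P,\gamma(\cdot))$ satisfies $f''+f\leq0$, in the sense of distributions, along any closed geodesic $\gamma$. This gives
\[
f(t)+f(t+\pi)=\int_0^\pi(f''+f)(t+\tau)\sin\tau\,d\tau\leq0 .
\]
As $f\geq-o(1)$, we get $|f|\leq o(1)$, so $\gamma$ stays within $o(1)$ of $L$.

Near $L$, the complex $M$ is a union of convex quadrilaterals, one along each edge of $L$, glued along sides nearly perpendicular to $L$. The geodesic $\gamma$ crosses each quadrilateral it enters from one of these sides to the other, and then passes to a different quadrilateral. So it follows a closed reduced path in $L$, and its length is at least $1-o(1)$ times the girth of $L$. Since $X$ and $X'$ are strict, \eqref{eq:large} follows. In particular $C$ is locally CAT(0).

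\emph{Step 3: the bottom.} The dihedral angles of the blocks along the bottom edges tend to $\pi/2$. This gives \eqref{eq:almost} for edges. Now let $M$ be the link of a bottom vertex, and fix $\varepsilon>0$. Outside the $\varepsilon$-ball about $P$, the complex $M$ converges, with bi-Lipschitz constants tending to $1$, to the corresponding part of the spherical cone $P*L$. In this cone, points of $L$ are at distance $\min\{\pi,d_L\}$. A path between points of $L$ which enters the $\varepsilon$-ball has length at least $\pi-2\varepsilon-o(1)$. Thus \eqref{eq:almost} holds for large $R$. By Lemma \ref{lem:glue}, the simply connected complex $Y\cup_XC$ is CAT(0).

\emph{Step 4: excursions at the top are longer than $\pi$.} Let $\Lambda$ and $L$ be the links of a vertex $y^*$ in $C$ and in $X_R$. Put $J=\{y\}$ if $y$ is an old vertex. For a new vertex $y=y_i$, let $J$ be $\{a\}$, $e$ or $\{b\}$ according as $i<j$, $i=j$ or $i>j$. Let $I\subset\Lambda$ be the set of directions from $y^*$ to the points of $J$. For $s\in J$ and an edge $[y,y']$ of $X'$,
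\begin{align}
\langle y'^*-y^*,s-y^*\rangle
&=\tfrac12\big(|y'^*-O|^2-|y^*-O|^2-|y'^*-y^*|^2\big)+\langle y'^*-y^*,s-(2y^*-O)\rangle\notag\\
&\longrightarrow-\tfrac18\,h_{y,s}(y'-y).\label{eq:limit}
\end{align}

Let $S\in I$ be the direction to $s$. Let $\Lambda_S$ be the union of the spherical triangles spanned by $S$ and the edges of $L$, each measured in the coordinates of the block containing that edge. In polar coordinates about $S$, it is a region $\{r\leq r_S(\xi)\}$ over a graph $G_S$. Both $G_S$ and $L$ tend to $\Lk(y,X')$. The function $b_S=-\cot r_S$ is linear on each sector, and \eqref{eq:limit} says that $2R\,b_S\to h_{y,s}$, uniformly in $s$. So all $b_S$ are strictly convex for large $R$.

If $I$ is a point, then $\Lambda_S=\Lambda$. If $y=y_j$, then $I$ is an arc $[S_a,S_b]$, and the polygons of $\Lambda$ are glued along a broken arc $W=\xi_-S_aS_b\xi_+$ with $\xi_\pm\in L$. In this case $\Lambda_{S_a}$ arises from $\Lambda$ by cutting along $S_aS_b\xi_+$, adding the triangle $S_aS_b\xi_+$ to each polygon, and regluing along $S_a\xi_+$. The description of $\Lambda_{S_b}$ is symmetric.

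Condition (C1) for $b_S$ means that any two edges of $L$ with a common vertex make an angle greater than $\pi$ in $\Lambda_S$. Near each vertex of $L$, the complex $\Lambda$ agrees with some $\Lambda_S$, so the same is true in $\Lambda$. Since the links of the top edges are trees, this gives a positive margin at these edges.

Suppose that $\gamma$ is an excursion in $\Lambda$ from $x$ to $x'$, of length $l\leq\pi$. Assume first that it passes through a point $S\in I$. The spherical distance from $S$, measured in the blocks, is a well-defined $1$-Lipschitz function on $\Lambda$. Hence
\[
l\geq r_S(x)+r_S(x')\geq\pi-o(1).
\]
As $\Lambda$ is CAT(1), $\gamma$ is minimizing, and so $d_L(x,x')\geq\pi-o(1)$. By (C2) for $h_{y,s}$ and compactness, $b_S(x)+b_S(x')>0$ for large $R$. This means $r_S(x)+r_S(x')>\pi$, a contradiction.

Assume next that $\gamma$ misses $I$. Then it is an excursion in some $\Lambda_S$ which misses $S$. This needs an argument only for $y=y_j$. In that case $W$ consists of three sides of a convex spherical quadrilateral lying on the outer side of the wall. A great circle arc shorter than $\pi$ between two points of $W$ stays in this quadrilateral, and $\gamma$ cannot run along $W$ without meeting $I$. So at most one interior point of $\gamma$ lies on $W$, and we can take $S=S_a$ or $S=S_b$.

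Now $\gamma$ projects to a locally injective path in $G_S$ of length $T\leq\pi$, which we parametrize by arc length $t$. The function $g=-\cot r$ along $\gamma$ satisfies $g''+g=0$. So $f=b_S-g$ is positive on $(0,T)$ and zero at both ends, and by (C1) $f''+f$ is a sum of positive point masses at the vertices passed. But
\[
\int_{(0,T)}(f''+f)\sin t\,dt=f'(T^-)\sin T\leq0 .
\]
Thus no vertex is passed. Then $T<\pi$ and $f''+f=0$, which forces $f=0$, again a contradiction.

\emph{Step 5: the margin.} Fix a large $R$, and suppose that there is no positive margin at $y^*$. Then a sequence of excursions converges to a local geodesic $\gamma$ in $\Lambda$, of length $l\geq\pi$, whose endpoints $x,x'\in L$ satisfy $l+\min\{\pi,d_L(x,x')\}\leq2\pi$. If $\gamma$ were contained in $L$, it would pass through a vertex of $L$ at an angle greater than $\pi$. All nearby geodesics would pass through this vertex too, which excursions do not. So $\gamma$ contains an excursion, and $l>\pi$ by Step 4.

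A shortest path in $L$ therefore closes $\gamma$ up to a loop of length at most $2\pi$. For $0<t<l-\pi$ the points $\gamma(t)$ and $\gamma(t+\pi)$ are at distance $\pi$, so the rest of the loop is a geodesic between them. Hence the loop is a closed geodesic, contrary to \eqref{eq:large}.
\end{proof}

\section{Moving an axis into the one-skeleton}\label{sec:axis}

A \emph{broken line} in a strict complex is a bi-infinite concatenation of geodesic segments, called \emph{pieces}, which join vertices, contain no other vertices, and meet at angles greater than $\pi$. It is a geodesic. A periodic broken line persists under small changes of the edge lengths, and its pieces keep passing through the same simplices.

\begin{lem}\label{lem:arcs}
Let $X$ be strict and let $w\in\Gamma$ have infinite order. There is a good bending $X'$ in which $w$ translates a broken line, each of whose pieces lies in one of the polygons $\Delta'$.
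\end{lem}

\begin{proof}
Replace the sides of each triangle by circular arcs of radius $\varrho$ bulging into the triangle, and glue the resulting curvilinear triangles to a space $\hat X$. Take $\varrho$ so large that the links of the old vertices still have girth greater than $2\pi$, and that $\varrho\geq10|e|$ for all edges $e$. Marking finitely many points on each arc gives inscribed polygons $S_e$. The complex obtained by removing these satisfies (c). The space $\hat X$ is a limit of such complexes, so it is CAT(0) and the arcs are geodesics in it.

Let $\hat A\subset\hat X$ be an axis of $w$. It meets each arc in a connected set, so it is a locally finite concatenation of straight segments and subarcs. Mark the endpoints of all of these, and their translates. Add more marks so that the closed disc having a side of $\Delta'$ as diameter contains no other vertex of $\Delta'$. To achieve this, put the marks nearest to the old vertices at one and the same small distance from them, and mark the remaining parts of the arcs densely.

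Replace the subarcs in $\hat A$ by the inscribed chains, and keep the straight segments. The link of a vertex in the polygonal complex arises from its link in $\hat X$ by lengthening the contribution of each curvilinear triangle at both ends. The angles of $\hat A$ are at least $\pi$. So the angles of the new line at vertices exceed $\pi$, except where it runs straight on inside one polygon $\Delta'$. It is thus a concatenation of straight segments, each joining two vertices within one $\Delta'$, which meet at angles greater than $\pi$.

Now move the marks slightly along the arcs, so that each $S_e$ has a unique farthest vertex and no three vertices of a $\Delta'$ are collinear. This is possible because these vertices lie in distinct orbits. Replace each segment by the shortest path in $\Delta'$ between the same vertices. Such a path has a reflex angle at any vertex it passes. We obtain the required broken line.

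It remains to find the triangulation and the weight. By the condition on discs, $\Delta'$ is a union of cells of the Delaunay decomposition of its vertex set. First take $z=0$. On a cell with circumcentre $q$ we have $h_y=2\langle\,\cdot\,,q-y\rangle$. The function $h_y$ is positive on the link, so (C2) holds. Condition (C1) holds between different Delaunay cells of $\Delta'$. At a side of $\Delta'$ the inward derivative of $h_y$ is positive, since $q$ lies on the inner side of its line.

Let $y$ be a new vertex of $S_e$, with adjacent sides of lengths $l_-$ and $l_+$. Its link consists of arcs of length $\pi+\delta$ with common endpoints, where $\delta\leq(l_-+l_+)/\varrho\leq1/5$. Let $t\in[0,\pi+\delta]$ be the angle from the first side. For $s\in e$ the vector $s-y$ points into $S_e$, so $\langle\,\cdot\,,y-s\rangle$ is the function
\[
\lambda(t)=-|y-s|\cos(t+\varphi),\qquad\text{where }0\leq\varphi\leq\pi-\delta .
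\]
Its inward derivatives at both endpoints are nonnegative, so adding $4\lambda$ preserves (C1). Two directions at distance at least $\pi$ have coordinates $t\leq t'$ with $\pi\leq t+t'\leq\pi+2\delta$. In the formula
\[
\lambda(t)+\lambda(t')=-2|y-s|\cos\Big(\frac{t+t'}2+\varphi\Big)\cos\frac{t'-t}2
\]
the first cosine is then nonpositive. So the sum is nonnegative if $t'-t\leq\pi$. Otherwise it is at least $-|e|\delta$, and $t<\delta$, $t'>\pi$. In that case we use $h_y(t)\geq l_-\cos t$, which follows from $h_y(0)=l_-$, $h_y'(0)>0$ and $h_y''+h_y\geq0$, and the corresponding bound at the other endpoint. We get
\[
h_{y,s}(t)+h_{y,s}(t')\geq(l_-+l_+)\big(\cos\delta-4|e|/\varrho\big)>0 .
\]

Finally take a small generic weight $z$, and triangulate $\Delta'$ by the lower convex hull of the points $(y,|y|^2+z(y))$. This refines the Delaunay decomposition, and (C1) holds at all diagonals. The other inequalities were strict, so they persist.
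\end{proof}

The \emph{carrier} of a path is the smallest subcomplex containing it. A path is \emph{short} if the vertices of its carrier lie in distinct orbits. The pieces in Lemma \ref{lem:arcs} are short.

\begin{lem}\label{lem:split}
Let $X$ be strict, with a regular weight. Suppose that $w$ translates a broken line, one period of which is a concatenation of short paths $c_1,\dots,c_m$, each a union of pieces. If $c_i$ is not an edge path, then there is a good bending in which the same hypotheses hold, $c_i$ crosses one edge fewer, and those $c_k$ which were edge paths still are.
\end{lem}

\begin{proof}
Take a piece of $c_i$ which is not an edge. It starts at a vertex $v$ and crosses the opposite edge $e$ of a triangle at an interior point $q$. Let $S_e$ be a triangle whose apex $y$ lies at height $\kappa$ above the point of $e$ at signed distance $t$ from $q$. Leave the edges of the other orbits unbent. Each triangle containing $e$ is replaced by two triangles, separated by a diagonal from $y$.

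For $t=\kappa=0$ this is just a subdivision. If we set $z(y)=\psi(q)$, then $\psi$ does not change. So (C1) holds except at the diagonals, where there is equality. Also (C2) holds at the old vertices, and it holds at $y$ with $\geq$ in place of $>$. Now decrease $z(y)$ slightly. This adds a positive function to $h_y$ and makes (C1) strict at both ends of the diagonals, so the weight becomes regular. The term $4\langle\,\cdot\,,y-s\rangle$ is a multiple of the coordinate along $e$, which affects neither (C1) nor (C2). By openness, the bending is good for all small $t$ and all small $\kappa>0$.

Consider the finitely many pieces, of the line or of its translates, which cross $e$ at $q$. Being short, they cross no other translate of $e$. For such a piece, join $y$ to its endpoints by geodesics. Let $\theta^\pm(t,\kappa)$ be the angles between these geodesics at $y$, measured through the two halves of $e$. By unfolding the triangles along the piece, we see that $\theta^\pm$ are smooth, and that
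\[
\theta^\pm(0,0)=\pi,\qquad\partial_t\theta^+(0,0)=-\partial_t\theta^-(0,0)\neq0,\qquad\theta^++\theta^->2\pi\quad\text{for }\kappa>0 .
\]
Fix a small $\kappa>0$. Each of $\theta^\pm$ takes the value $\pi$ for exactly one $t$ near $0$, and both exceed $\pi$ on the nonempty open interval between these two values. Choose $t$ in this interval for our chosen piece, and such that $\theta^\pm\neq\pi$ for all the others.

The chosen piece now becomes two pieces, the first of which is the edge $[v,y]$. Any other piece through $q$ either becomes two pieces or avoids $y$. A piece equal to a translate of $e$ becomes two edges meeting at an angle greater than $\pi$. The remaining pieces, and the old angles, change only slightly. So we again have a broken line.

The carrier of each $c_k$ contains at most one translate of $e$. It thus gains at most one vertex, which belongs to a new orbit, and $c_k$ remains short. The carrier of $c_i$ contains just two triangles at $e$, and in both of them $c_i$ issues from $y$. So $c_i$ crosses none of the new edges.
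\end{proof}

\begin{prop}\label{prop:axis}
Let $(\Gamma,Y,X)$ be a stage and let $w\in\Gamma$ have infinite order. By attaching a finite, positive number of collars we can reach a stage which satisfies the hypothesis of Proposition \ref{prop:cone}.
\end{prop}

\begin{proof}
Apply Proposition \ref{prop:collar} to the bending of Lemma \ref{lem:arcs}. The hypotheses of Lemma \ref{lem:split} are stable under rescaling and under small changes of the edge lengths. So they hold in $X_R$ for large $R$, with the pieces of one period as $c_1,\dots,c_m$. Apply Lemma \ref{lem:split} and Proposition \ref{prop:collar} alternately until $c_1$ is an edge path. Then do the same for $c_2,\dots,c_m$.
\end{proof}

\section{Proofs of the main theorems}\label{sec:proofs}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Take a finite simplicial graph whose fundamental group $\Gamma_0$ is free of rank $2$, and attach an equilateral triangle by one side to each edge. Let $X_0=Y_0$ be the universal cover. The links are forests and there are no excursions, so $(\Gamma_0,Y_0,X_0)$ is a stage. It has $\chi=-1$. Enumerate the elements of $\Gamma_0$.

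Suppose that a stage $(\Gamma_k,Y_k,X_k)$ with $\chi(\Gamma_k,X_k)<0$ has been constructed, where $\Gamma_k$ is a quotient of $\Gamma_0$. Then $\Gamma_k$ is infinite. Otherwise $X_k$ would be finite and contractible, which would give $\chi=1/|\Gamma_k|$. An infinite group acting properly and cocompactly on a proper CAT(0)-space has an element of infinite order \cite{Sw99}. Let $w$ be the first element of the enumeration which has infinite order in $\Gamma_k$. Apply Proposition \ref{prop:axis}, and then Proposition \ref{prop:cone} with $N\geq2^{k+2}$. In the resulting stage $(\Gamma_{k+1},Y_{k+1},X_{k+1})$ the element $w$ has finite order. Collars do not change $\chi$, so we always have $\chi\leq-1/2$.

Let $\Gamma$ be the direct limit of the groups $\Gamma_k$. Every element of $\Gamma_0$ has finite order in some $\Gamma_k$. It then fixes a point of $X_k$, so this order is a power of $p$. Thus $\Gamma$ is a $p$-group. If it were finite, it would be finitely presented and hence equal to some $\Gamma_k$. So it is infinite.

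The inclusions $Y_k/\Gamma_k\subset Y_{k+1}/\Gamma_{k+1}$ induce equivariant cellular maps $Y_k\to Y_{k+1}$. Outside $X_k$ these are open local isometries. Let $o$ be a vertex of $X_0$, and denote its images by the same letter. A path from $o$ to $X_k$ must cross at least $k$ collars, so $d(o,X_k)\geq k$. Since local geodesics in CAT(0)-spaces are geodesics, the open ball $B(o,k)\subset Y_k$ embeds isometrically in $Y_{k+1}$. Its image is the whole ball of radius $k$, because geodesics from $o$ of length less than $k$ lift.

The direct limit $Y$ of the complexes $Y_k$ is therefore an increasing union of these balls. It is a proper, locally finite, piecewise Euclidean CAT(0)-complex of dimension $3$, and $\Gamma$ acts on it cellularly. The stabilizer of $o$ is trivial in each $\Gamma_k$, and so in $\Gamma$. As balls contain only finitely many vertices, the action is properly discontinuous. An equivariant subdivision makes $Y$ simplicial.
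\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:two}]
Let $S$ be a basis of $\Gamma_0$, and put $D(x)=\max_{s\in S}d(x,sx)$. The infinite group $\Gamma_k$ acts properly and cocompactly on $X_k$, so $\inf D>0$ on $X_k$. Rescale $X_k$ so that $\inf D=1$, and choose $x_k\in X_k$ with $D(x_k)\leq2$. Let $Z$ be an ultralimit of the pointed spaces $(X_k,x_k)$. It is a complete CAT(0)-space, and its dimension is at most $2$ since ultralimits preserve upper bounds on the dimension \cite[Proposition 6]{IK26}. The group $\Gamma_0$ acts on $Z$ with $\inf D\geq1$. Each relation of $\Gamma$ holds in all but finitely many $\Gamma_k$, so this is an action of $\Gamma$, and it has no fixed point in $Z$.

A CAT(0)-space of dimension at most $1$ is a real tree, on which $\Gamma$ would fix a point \cite[Proposition II.2.15]{MS84}. Hence $\dim Z=2$. Suppose that $\Gamma$ fixes a point of $\partial Z$. Since $\inf D>0$ and $\Gamma$ has no nontrivial homomorphism to $\mathbb R$, \cite[Lemma 2.2]{HIJKW26} then gives a fixed point free action on a complete CAT(0)-space of smaller dimension. We have just seen that this is impossible.
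\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:law}]
Let $\mu$ be the uniform measure on the generators of $G$ and their inverses. Propositions 9, 11 and 13 of \cite{IK26}, which rest on \cite{Iz23}, are combined in Section 4 of that paper to prove the following. If $G$ acts without a fixed point on a complete finite-dimensional CAT(0)-space, and $\mu$ has zero drift for every action on such a space, then $G$ acts without a fixed point on a finite-dimensional Euclidean space. The drift vanishes by Proposition \ref{prop:drift} in the appendix, and the theorem follows.
\end{proof}

\begin{rem}\label{rem:shapes}
No counterexample to Conjecture \ref{conj} is piecewise Euclidean with finitely many shapes. By \cite[Theorem A]{Sc26}, a finitely generated group of elliptic isometries of a complete finite-dimensional CAT(0)-space fixes a point if $d(x,\Fix g)\leq K\,d(x,gx)$ for a uniform constant $K$. To verify this, subdivide barycentrically, so that no element takes a vertex to an adjacent one. Let $q$ be the projection of $x\notin\Fix g$ to $\Fix g$, lying in the interior of a simplex $\sigma$. The direction $\xi$ of $[q,x]$ lies in $\Lk(\sigma)$, at distance at least $\pi/2$ from every point fixed by $g$. If $g$ moves $\xi$ by $\varepsilon$, then it fixes each vertex of $\Lk(\sigma)$ at which the barycentric coordinate of $\xi$ exceeds $K'\varepsilon$, where $K'$ depends only on the shapes. For small $\varepsilon$ it would thus fix a point close to $\xi$. So $\varepsilon$ is bounded from below, and comparison gives $K$.
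\end{rem}

\begin{rem}
Each collar roughly halves lengths. So $\Gamma$ has almost fixed points in the complex $Y$ and fixes a point of $\partial Y$, in contrast to its action on $Z$. We do not know whether a finitely generated torsion group can act on a finite-dimensional CAT(0)-complex with no fixed point in the complex or at infinity.
\end{rem}

\section*{Appendix: the drift of random walks on groups with short relations}

Let $G$ act by isometries on a CAT(0)-space with base point $o$, and let $\mu$ be as above. Write $|g|=d(o,go)$ and $L_n=\sum_g|g|\,\mu^{*n}(g)$. The drift is $\ell=\lim L_n/n$. The idea of interchanging independent blocks of the walk in the next proof is from \cite[Lemma 3.2]{HIJKW26}.

\begin{prop}\label{prop:drift}
If $\sum_k\rel(2^k)^{-2}=\infty$, then $\ell=0$.
\end{prop}

\begin{proof}
The \emph{defect} of a closed polygon at a vertex $x$ with neighbours $x_\pm$ is
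\[
\delta=d(x_-,x)+d(x,x_+)-d(x_-,x_+).
\]
We claim that a closed polygon through $o$ with $m$ sides, all of length in $[l,4l]$, has a vertex of defect at least $cl/m^2$, where $c>0$ is absolute. Let $x$ be a vertex farthest from $o$, at distance $r\leq4lm$. We may assume that $\delta\leq l$ at $x$. Let $q\in[x_-,x_+]$ be the point at distance $d(x_\pm,x)-\delta/2$ from $x_\pm$. CAT(0) comparison gives $d(o,q)^2\leq r^2-l^2/4$ and $d(x,q)^2\leq5l\delta$. Hence
\[
\sqrt{5l\delta}\geq r-d(o,q)\geq\frac{l^2}{8r}\geq\frac l{32m},
\]
which proves the claim.

Suppose that $\ell>0$. Let $g_1,\dots,g_4$ be independent with law $\mu^{*n}$. By the subadditive ergodic theorem, for large $n$ all $|g_i|$ lie in $[\ell n/2,2\ell n]$ with probability at least $1/2$. The elements $g_1g_2$ and $g_3g_4$ satisfy a nontrivial cyclically reduced relation of length at most $\rel(2n)$. Written in the letters $g_i^{\pm1}$, it defines a closed polygon in the orbit of $o$ with at most $2\rel(2n)$ sides.

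Cyclically consecutive letters of this word have different indices. So each defect of the polygon equals $|g|+|g'|-|gg'|$ for one of the $48$ pairs $(g,g')=(g_i^{\pm1},g_j^{\pm1})$ with $i\neq j$. Each of these quantities is nonnegative and, as $\mu$ is symmetric, has expectation $2L_n-L_{2n}$. By the claim, there is $c'>0$ such that for all large $n$
\[
\frac{L_n}n-\frac{L_{2n}}{2n}\geq\frac{c'\ell}{\rel(2n)^2}.
\]
Summed over $n=2^k$, the left side converges and the right side diverges. This contradiction proves the proposition.
\end{proof}

\begin{thebibliography}{HIJKW26}

\bibitem[Be00]{Be00} Bestvina, Mladen, Questions in geometric group theory, problem list (2000).

\bibitem[BH99]{BH99} Bridson, Martin R.; Haefliger, Andr\'e, Metric spaces of non-positive curvature. Grundlehren Math. Wiss., 319, Springer-Verlag, Berlin, 1999.

\bibitem[Br16]{Br16} Brown, Samuel, A gluing theorem for negatively curved complexes. J. Lond. Math. Soc. (2) 93 (2016); arXiv:1510.02716.

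\bibitem[Gr87]{Gr87} Gromov, Mikhael, Hyperbolic groups. Essays in group theory, Springer, 1987, 75--263.

\bibitem[Gr01]{Gr01} Gromov, Mikhael, CAT($\kappa$)-spaces: construction and concentration. Zap. Nauchn. Sem. POMI 280 (2001).

\bibitem[HIJKW26]{HIJKW26} Hou, Jiankun; Izeki, Hiroyasu; Ji, Ran; Karlsson, Anders; Wu, Yunhui, Torsion subgroups and fixed-point rigidity in CAT(0) geometry, preprint 2026, arXiv:2603.26158.

\bibitem[Iz23]{Iz23} Izeki, Hiroyasu, Isometric group actions with vanishing rate of escape on CAT(0) spaces. Geom. Funct. Anal. 33 (2023), no. 1, 170--244.

\bibitem[IK26]{IK26} Izeki, Hiroyasu; Karlsson, Anders, Torsion groups of subexponential growth cannot act on finite-dimensional CAT(0) spaces without a fixed point. Comment. Math. Helv. (2026), doi:10.4171/cmh/617; arXiv:2404.19273.

\bibitem[Kl99]{Kl99} Kleiner, Bruce, The local structure of length spaces with curvature bounded above. Math. Z. 231 (1999), no. 3, 409--456.

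\bibitem[MW13]{MW13} Mart\'{\i}nez-Pedroza, Eduardo; Wise, Daniel T., Coherence and negative sectional curvature in complexes of groups. Michigan Math. J. 62 (2013); arXiv:1307.7929.

\bibitem[MS84]{MS84} Morgan, John W.; Shalen, Peter B., Valuations, trees, and degenerations of hyperbolic structures. I. Ann. of Math. (2) 120 (1984), no. 3, 401--476.

\bibitem[NOP22]{NOP22} Norin, Sergey; Osajda, Damian; Przytycki, Piotr, Torsion groups do not act on 2-dimensional CAT(0) complexes. Duke Math. J. 171 (2022), no. 6, 1379--1415.

\bibitem[Sa95]{Sa95} Sageev, Michah, Ends of group pairs and non-positively curved cube complexes. Proc. London Math. Soc. (3) 71 (1995), no. 3, 585--617.

\bibitem[Sc26]{Sc26} Schillewaert, Jeroen, A local-to-global fixed point theorem for CAT(0) spaces with a uniform elliptic gap, preprint 2026, arXiv:2610.41468.

\bibitem[Sw99]{Sw99} Swenson, Eric, A cut point theorem for CAT(0) groups. J. Differential Geom. 53 (1999), no. 2, 327--358.

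\end{thebibliography}
\end{document}
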